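# Stable geometry and direct decomposition of tensor networks with loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fundamental theorem of tensor networks says that two normal networks represent the same tensor only if their cores agree up to gauge. We prove a stable form of this theorem on every graph of bounded degree. The cosine of the angle between the two tensors is at most $\exp(-\mathrm{dist}^2/C)$, where $\mathrm{dist}$ is the $\ell_2$ distance between the cores modulo gauge and scaling. Only one of the two networks has to be normal. The constant $C$ is polynomial in a local condition number and independent of the order $d$. No spectral gap or decay of correlations is assumed. The proof is an algorithm that computes the cores from local Gram matrices by finitely many eigenvalue decompositions. We draw three consequences for tensor rings and projected entangled pair states (PEPS). Normal tensors form an embedded submanifold with curvature $O(\sqrt d)$. Every tensor can be approximated within a factor $O(\sqrt d)$ of the best well-conditioned network, the same order as for the tensor train SVD. Well-conditioned injective or normal PEPS can be learned in polynomial time from single-site measurements.

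## 1. Introduction

A tensor network stores a tensor of order $d$ through $d$ small cores placed on the vertices of a graph. When the graph is a path, one obtains the tensor train (TT) format, whose theory is quantitative and constructive. Tensors of fixed TT rank form an embedded manifold [15]. Successive singular value decompositions compute the cores, and they approximate an arbitrary tensor within a factor $\sqrt{d-1}$ of the optimum [21]. Quantum states in this format can be learned in polynomial time [8].

We study graphs with loops. A cycle gives the tensor ring (TR) format,
$$X(i_1,\dots,i_d)=\operatorname{tr}\big(A_1(i_1)A_2(i_2)\cdots A_d(i_d)\big),$$
and a lattice gives projected entangled pair states (PEPS) [7]. In general we write $X=\tau(A)$ for the tensor represented by the cores $A=(A_v)$. It is unchanged by a *gauge transformation*, which places a matrix and its inverse on an edge. An edge on a loop does not separate the graph, so no unfolding of $X$ isolates it, and the TT arguments break down. The image of $\tau$ need not even be closed [17].

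**Related work and motivation.** A network is *injective* if each core is injective as a map from its edge indices to its mode index. It is *normal* if this holds for suitable blocks of cores. Molnar et al. [18] proved that normal networks with exactly the same tensor are gauge equivalent. Gao, Peng, and Yuan [12] built on this result to construct the quotient manifold of injective tensor rings. They showed that its image is immersed and left open whether it is embedded, the obstacle being continuity of the inverse of $\tau$. Quotient geometries of other formats appear in [13, 22], and dimensions of tensor network varieties in [2].

These results do not say how accurately a tensor determines its cores, or how the answer depends on $d$. For translation-invariant chains, transfer matrices show that inequivalent normal cores give asymptotically orthogonal tensors [7]. For PEPS, Cirac, Garre-Rubio, and Pérez-García [6, Question 12] ask whether two cores that generate nearby states at all large sizes are locally related.

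The computational problem is in a similar state. Chen, Chen, and Zhang [5] recover generic tensor rings in finitely many steps, and they leave open general unequal ranks and small mode sizes. Exact equivalence tests for the trace of a matrix product are studied in [20]. The rounding procedure of [10] handles loops but has no quasi-optimality guarantee on them. For PEPS tomography, sample bounds are given in [23], and the algorithms of [4] are exponential in a width parameter of the graph. Anshu and Arunachalam [1, Question 12] ask whether an injective PEPS itself, and not only its parent Hamiltonian, can be learned efficiently. A natural obstacle is that computing local expectation values is postBQP-hard even for injective PEPS with constant condition number [14].

**Contributions.** Let $A$ be normal with local condition number $\kappa$ (Definition 2.2). Let $B$ be *any* tuple of cores of the same format with $\tau(B)\neq0$. Our main result, Theorem 3.5, provides a gauge transformation $g$ such that
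$$\cos\angle\big(\tau(A),\tau(B)\big)\le\exp\Big(-\frac1C\sum_v\sin^2\angle\big(A_v,(B\cdot g)_v\big)\Big).\tag{1.1}$$
Here $C$ is polynomial in $\kappa$ and independent of $d$ and of the mode sizes. Polynomial dependence on $\kappa$ is necessary. On large periodic lattices, generic cores are normal for all ranks and all mode sizes $n\ge2$.

Inequality (1.1) answers the question of [6] when one core is normal and the other has no larger ranks. It also shows that normal tensors on any graph form an embedded submanifold with an explicit curvature bound, which settles the question of [12].

We prove (1.1) by analyzing a deterministic algorithm that computes each core from local data and never contracts the whole network. The same algorithm gives quasi-optimal approximation and exact completion from $O(d)$ entries. It also gives tomography in time polynomial in $d$ and $\kappa$, which answers the question of [1] for polynomially bounded $\kappa$. Table 1 compares the results with the TT theory.

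*Table 1. Tensor trains and networks with loops.*

| Property | Tensor train | Normal network of bounded degree |
|---|---|---|
| Direct decomposition | TT-SVD [21] | Algorithm 1 |
| Embedded submanifold | [15] | Theorem 3.8 |
| Quasi-optimality factor | $\sqrt{d-1}$ | $C\sqrt d$ against $\kappa$-normal tensors (Theorem 4.1) |
| Polynomial-time tomography | [8] | Corollary 4.3 |

Two ideas come from the exact theory [7, 18]: the use of local ranges, and the realization of a matrix on an edge by an operator on a neighboring injective block. We add a stable reconstruction from these objects, and two orthogonality arguments that pass from local errors to global ones.

**Organization.** Section 2 defines normal networks. Section 3 proves (1.1) and its geometric consequences. Section 4 treats approximation, completion, and tomography, and Section 5 concludes.

## 2. Preliminaries

This section fixes the notation and the class of networks.

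### 2.1. Notation for linear algebra

We work over $\mathbb F=\mathbb R$ or $\mathbb C$. Over $\mathbb R$, Hermitian means symmetric and unitary means orthogonal. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the operator norm of a map. The Frobenius and trace norms are $\|\cdot\|_{\rm F}$ and $\|\cdot\|_1$. Spaces of matrices carry the Frobenius inner product.

We write $M^+$ for the pseudoinverse, $\operatorname{cond}(M)=\|M\|\|M^+\|$, and $\sigma_{\min}(M)=\min_{\|x\|=1}\|Mx\|$. The $j$-th largest eigenvalue is $\lambda_j$, the matrix units are $E_{ij}$, and $\Pi_S$ is the orthogonal projector onto $S$. Angles are between lines: $\cos\angle(x,y)=|\langle x,y\rangle|/(\|x\|\|y\|)$.

A *density matrix* is positive semidefinite with trace one. The *Gram matrix* on $H$ of a unit vector $Z\in H\otimes H'$ is the density matrix $\operatorname{tr}_{H'}(ZZ^*)$, that is, the unfolding of $Z$ times its adjoint. The Gram matrices of unit vectors $Z,Z'$ differ by at most $2\sin\angle(Z,Z')$ in trace norm.

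We use two standard facts [9].

- **(P1)** Let $M,\hat M$ be Hermitian with $\lambda_j(M)-\lambda_{j+1}(M)\ge\gamma>0$. The projectors onto their $j$ leading eigenvectors differ by at most $2\|M-\hat M\|/\gamma$.
- **(P2)** If $\|\Pi_S-\Pi_{\hat S}\|\le\eta<1$, every orthonormal basis of $\hat S$ is within $2\eta$, vector by vector, of an orthonormal basis of $S$.

### 2.2. Tensor networks

Fix a connected simple graph with vertex set $V$, where $|V|=d\ge2$. Fix mode sizes $n_v$ and edge ranks $r_e$. For $R\subseteq V$, let $\partial R$ be the set of edges with exactly one end in $R$, and put
$$H_R=\bigotimes_{v\in R}\mathbb F^{n_v},\qquad W_R=\bigotimes_{e\in\partial R}\mathbb F^{r_e}.$$
A *core* is a matrix $A_v:W_v\to H_v$, also regarded as a vector in $H_v\otimes W_v$. Summing over the indices of the edges inside $R$ gives a matrix $A_R:W_R\to H_R$. The represented tensor is $\tau(A)=A_V$. Let $S_R(A)$ be the range of $A_R$. Then
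$$\|A_R\|_{\rm F}\le\prod_{v\in R}\|A_v\|_{\rm F},\qquad S_\Lambda(A)\subseteq S_R(A)\otimes H_{\Lambda\setminus R}\quad(R\subseteq\Lambda).\tag{2.1}$$
The first relation is the Cauchy–Schwarz inequality. The second follows by contracting $R$ first.

A *gauge* is a family $g_{vw}\in\mathrm{GL}(r_{vw})$, indexed by ordered pairs of adjacent vertices, with $g_{wv}=g_{vw}^{-\top}$. It acts by
$$(A\cdot g)_v=A_v\bigotimes_{w\sim v}g_{vw}$$
and preserves $\tau$. Any rescaling of the cores by factors with product one is realized by a scalar gauge on a spanning tree.

### 2.3. Normal networks

The next definition is a local version of the blocking conditions in [18].

**Definition 2.1 (block system).** A block system assigns a vertex set $R_{vw}\ni v$ to each ordered pair of adjacent vertices, and a family $\mathcal N_e$ of vertex sets to each edge. All these sets are called *blocks*. We require the following.

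- **(B1)** For $e=vw$, the blocks $R_{vw}$ and $R_{wv}$ are disjoint, and $e$ is the only edge between them. Put $Q_e=R_{vw}\cup R_{wv}$.
- **(B2)** For each $v$, the blocks $R_{wv}$ with $w\sim v$ are pairwise disjoint. Put $T_v=\{v\}\cup\bigcup_{w\sim v}R_{wv}$.
- **(B3)** The blocks in $\mathcal N_e$ avoid $Q_e$ and cover all its outside neighbors. Let $\Lambda_e$ be their union with $Q_e$.

The system has *locality* $b$ if all degrees, block sizes, and numbers $|\mathcal N_e|$ are at most $b$, and each of the regions $\Lambda_e,T_v$ meets at most $b$ of these regions, itself included.

By greedy coloring, the regions $\Lambda_e,T_v$ split into $b$ classes, each consisting of pairwise disjoint regions.

**Definition 2.2 (normality).** A tuple $A$ of nonzero cores is *$\kappa$-normal* if
$$\sigma_{\min}(A_R)\ge\kappa^{-1}\prod_{v\in R}\|A_v\|_{\rm F}\quad\text{for every block }R.$$
It is *normal* if it is $\kappa$-normal for some $\kappa$. The same words apply to $\tau(A)$.

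*Injective networks.* On any graph, single vertices form a block system, with $b$ depending only on the maximum degree. Normality then means that every core has full column rank. On a cycle this is the class studied in [12].

*Periodic lattices.* On $(\mathbb Z/L)^m$ with $L\ge3\ell$, cubes of side $\ell$ form a block system, with $b$ depending only on $m$ and $\ell$. The case $m=1$ is the tensor ring. To see this, let $u_i$ be the coordinate vectors, let $s_{ij}=\operatorname{sign}(j-i)$, and set
$$\Sigma_i=\{x:0\le x_i<\ell,\ \ 0\le s_{ij}x_j<\ell\text{ for }j\ne i\},\qquad R_{wv}=w\pm\Sigma_i\ \text{ for }w=v\pm u_i.$$
The two cubes of an edge lie in adjacent slabs, and their cross sections share one point. This gives (B1). The cubes at $v\pm u_i$ are disjoint. If the cubes at $v+\epsilon u_i$ and $v+\epsilon'u_j$ met, with $i\neq j$ and signs $\epsilon,\epsilon'$, then $\epsilon\epsilon'$ would equal both $s_{ij}$ and $s_{ji}=-s_{ij}$. This gives (B2). Finally, a vertex outside $Q_e$ lies in one of the two slabs or in the remaining slab, whose width is at least $\ell$. Within its slab it lies in a cube avoiding $Q_e$, which gives (B3).

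Normality is known to be generic; see [16] for the translation-invariant case. We record a quantitative version.

**Proposition 2.3.** *Fix $m\ge1$, a common mode size $n\ge2$, and a common rank $r\ge2$. Let $\ell=2m\lceil\log_nr\rceil$ and $L\ge3\ell$. Then almost every tuple on $(\mathbb Z/L)^m$ is normal.*

*Moreover, take any cores of Frobenius norm at most one and add independent centered Gaussian noise of standard deviation $\sigma\in(0,1]$ to each entry. With probability at least $1-\delta$, the result is $\kappa$-normal with $\kappa\le(2d/(\sigma\delta))^{c}$, where $c=c(m,n,r)$.*

*Proof.* Cut each axis-parallel line of a cube $R$ into two halves. Each half ends in one boundary edge. Assign the vertex $x$ to the direction $i\equiv\sum_jx_j\pmod m$. Every half-line then contains exactly $\lceil\log_nr\rceil$ vertices assigned to its own direction.

Choose cores with entries $0$ and $1$ that copy the boundary index along each half-line, fix the index on the cut edges, and write the base-$n$ digits of the boundary index at the assigned vertices. Then $A_R$ sends distinct basis vectors to distinct basis vectors. Hence some maximal minor $f$ of $A_R$ is a nonzero homogeneous polynomial in the cores, say of degree $j$. This proves the first claim.

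As a polynomial in the standardized noise, the minor has top-degree part $\sigma^jf$. By equivalence of norms on polynomials of degree at most $j$, its $L^2$ norm is at least a constant times $\sigma^j$. The Carbery–Wright inequality [3] states that $\Pr(|p|\le t\|p\|_{L^2})=O(jt^{1/j})$ for a nonzero polynomial $p$ of degree at most $j$ in Gaussian variables. We apply it to all $d$ cubes, and we bound all core norms by $O(\sqrt{d/\delta})$ using Markov's inequality. The claim follows from $|f|\le\sigma_{\min}(A_R)\|A_R\|^{\dim W_R-1}$. ∎

**Conventions.** From now on a block system of locality $b$ is fixed, $A$ is $\kappa$-normal, and $P_R$ is the orthogonal projector onto $S_R(A)$. Rescaling changes no range or angle, so we assume $\|A_v\|_{\rm F}=1$. Every block then satisfies
$$\|A_R\|_{\rm F}\le1,\qquad\|A_R^+\|\le\kappa,\qquad\dim W_R\le\kappa^2.$$
The letter $C$ denotes a number that may change from line to line and satisfies $1\le C\le(2\kappa)^{c}$, where **$c$ depends only on $b$**. When an error level $\eta$ is given, $x\approx y$ means $\|x-y\|\le C\eta$.

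## 3. Stable geometry of normal tensor networks

We proceed as follows: 1) we show that local Gram matrices are well conditioned whatever the rest of the network is; 2) we round an approximate matrix algebra; 3) we recover the edges and then the cores; 4) we deduce (1.1); 5) we derive the embedded geometry and treat uniform networks.

### 3.1. Local Gram matrices

Put $D_e=\dim W_{Q_e}\le\kappa^4$ and $\mu=\kappa^{-2b-12}$.

**Lemma 3.1.** *Let $\mathcal K$ be a finite-dimensional Hilbert space and let $\psi\in S_{\Lambda_e}(A)\otimes\mathcal K$ be a unit vector. Its Gram matrix $\rho$ on $H_{Q_e}$ satisfies $\lambda_{D_e}(\rho)\ge\mu$.*

*Proof.* The unfolding of $\psi$ is $A_{Q_e}\Gamma$. Here $\Gamma$ has $D_e$ rows and is the contraction of the cores in $\Lambda_e\setminus Q_e$ with a boundary tensor. Since $\|A_{Q_e}\|\le1$, we have $\|\Gamma\|_{\rm F}\ge1$.

By (B3), $\partial Q_e$ splits into at most $b$ groups, where the edges of each group end in one block $R\in\mathcal N_e$. Applying a matrix $x$ to the indices of this group replaces $A_R$ in $\Gamma$ by
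$$A_R(x^\top\otimes I)=\big[A_R(x^\top\otimes I)A_R^+\big]A_R.$$
Thus $(x\otimes I)\Gamma=\Gamma O$ for some $O$ with $\|O\|\le\kappa\|x\|$. Every matrix unit on $W_{Q_e}$ is a product of at most $b$ such matrices of norm one. Therefore $E_{ij}\Gamma=\Gamma O_{ij}$ with $\|O_{ij}\|\le\kappa^b$.

Given a unit row vector $y$, choose $i$ with $|y_i|\ge D_e^{-1/2}$ and a row $j$ of $\Gamma$ of norm at least $D_e^{-1/2}$. Then
$$D_e^{-1}\le\|yE_{ij}\Gamma\|\le\kappa^b\|y\Gamma\|,$$
so $\Gamma\Gamma^*\succeq\kappa^{-2b-8}I$. By (B1), $A_{Q_e}$ is $A_{R_{vw}}\otimes A_{R_{wv}}$ composed with the insertion of an identity matrix on $e$. Hence $\sigma_{\min}(A_{Q_e})\ge\kappa^{-2}$. The claim follows from $\rho=A_{Q_e}\Gamma\Gamma^*A_{Q_e}^*$. ∎

### 3.2. Rounding a matrix algebra

An edge will appear in the data as a subspace close to a matrix algebra that is not closed under adjoints. We first make it so, using Perron–Frobenius theory for positive maps [11]. We then split it by Hermitian eigenproblems, in the spirit of [19].

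**Lemma 3.2.** *There is an absolute constant $c$ with the following property. Let $N=kr$, $J\in\mathrm{GL}(N)$, and $K\ge\max\{2,N,\operatorname{cond}(J)\}$. Put*
$$\mathcal A=\{J(I_k\otimes x)J^{-1}:x\in\mathbb F^{r\times r}\}.$$
*Suppose a subspace $\hat{\mathcal A}$ satisfies $\|\Pi_{\hat{\mathcal A}}-\Pi_{\mathcal A}\|\le\eta\le K^{-c}$. A procedure that uses only $(\hat{\mathcal A},k,r)$ returns a linear map $\hat\pi$ such that*
$$\|\hat\pi(x)-J(I_k\otimes gxg^{-1})J^{-1}\|\le K^c\eta\|x\|\quad\text{for all }x,$$
*for some $g\in\mathrm{GL}(r)$ with $\operatorname{cond}(g)\le K^c$.*

*Proof.* In this proof $C$ denotes a power of $K$ with an absolute exponent. Normalize $\|J\|=1$.

*Step 1: an invariant inner product.* Take an orthonormal basis $(\hat a_i)$ of $\hat{\mathcal A}$ and define $\hat\Phi(z)=\sum_i\hat a_iz\hat a_i^*$. The procedure computes the spectral projector $\hat{\mathsf P}$ of $\hat\Phi$ for its $k^2$ eigenvalues of largest modulus. Let $\hat\Omega$ be the Hermitian part of $\hat{\mathsf P}(I)$.

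By (P2), $\mathcal A$ has an orthonormal basis $a_i=J(I\otimes x_i)J^{-1}\approx\hat a_i$. The corresponding map $\Phi\approx\hat\Phi$ satisfies
$$\Phi(JzJ^*)=J(\mathrm{id}\otimes\phi)(z)J^*,\qquad\phi(y)=\sum_ix_iyx_i^*.$$
We let these maps act on complex matrices. The isomorphism $t\mapsto\sum_it_ix_i$ has singular values in $[1/C,C]$. Hence $v^*\phi(uu^*)v=\sum_i|\langle vu^*,x_i\rangle|^2$ lies in $[1/C,C]$ for all unit vectors $u,v$. It follows that
$$C^{-1}\operatorname{tr}(y)I\preceq\phi(y)\preceq C\operatorname{tr}(y)I\quad(y\succeq0),\tag{3.1}$$
and the same bounds hold for the adjoint $\phi^*$.

Brouwer's theorem gives density matrices $h,h'$ over $\mathbb F$ with $\phi(h)=\lambda h$ and $\phi^*(h')=\lambda'h'$. By (3.1), $h,h'\succeq I/C$ and $\lambda\in[1/C,C]$. Since $\operatorname{tr}(h'h)>0$, we have $\lambda'=\lambda$. Put
$$f(y)=\operatorname{tr}(h'y)/\operatorname{tr}(h'h),\qquad p(y)=f(y)h.$$
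Then $p^2=p$ and $\phi p=p\phi=\lambda p$.

By (3.1), there is $\theta\in[1/C,1/2]$ for which $\phi_1=(\phi/\lambda-\theta p)/(1-\theta)$ is a positive map. It preserves $f$, which is comparable to the trace on positive matrices. So all powers of $\phi_1$ are bounded by $C$. From $(\phi/\lambda)^j-p=(1-\theta)^j\phi_1^j(\mathrm{id}-p)$ we obtain
$$\|(\Phi/\lambda)^j-\mathsf P\|\le C(1-\theta)^j,\qquad\text{where }\mathsf P(JzJ^*)=J(\mathrm{id}\otimes p)(z)J^*.$$
The projector $\mathsf P$ has rank $k^2$. The resolvent
$$(\zeta-\Phi/\lambda)^{-1}=\frac{\mathsf P}{\zeta-1}+\sum_{j\ge0}\zeta^{-j-1}\big((\Phi/\lambda)^j-\mathsf P\big)$$
is bounded by $C$ outside the disjoint discs $|\zeta|<1-\theta/2$ and $|\zeta-1|<\theta/4$. For $\eta\le K^{-c}$ such a bound persists along the segment from $\Phi$ to $\hat\Phi$. Thus the second disc contains exactly the $k^2$ eigenvalues of $\hat\Phi/\lambda$ of largest modulus. Integrating over its boundary gives $\hat{\mathsf P}\approx\mathsf P$, and $\hat{\mathsf P}$ is real when $\mathbb F=\mathbb R$. Consequently,
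$$\hat\Omega\approx\Omega:=\mathsf P(I)=J(h_0\otimes h)J^*,\qquad h_0=(\mathrm{id}\otimes f)\big((J^*J)^{-1}\big).$$

Both $h_0$ and $\Omega$ have eigenvalues in $[1/C,C]$. The matrix $U=\Omega^{-1/2}J(h_0\otimes h)^{1/2}$ is unitary, and
$$\mathcal B:=\Omega^{-1/2}\mathcal A\,\Omega^{1/2}=U(I_k\otimes\mathbb F^{r\times r})U^*.$$
The procedure computes the orthogonal projector $\hat\Pi$ onto $\hat\Omega^{-1/2}\hat{\mathcal A}\,\hat\Omega^{1/2}$. It satisfies $\hat\Pi\approx\Pi:=\Pi_{\mathcal B}$. The map $\Pi$ preserves Hermitian matrices and commutes with left and right multiplication by elements of $\mathcal B$.

*Step 2: a minimal projector.* Start from $\hat P=I$. While $\hat P$ has rank $jk$ with $j\ge2$, do the following. For each $y$ in a fixed orthonormal basis of the Hermitian $N\times N$ matrices, let $\hat c_y$ be the Hermitian part of $\hat\Pi(\hat P(2I+y)\hat P)$. Choose $y$ and $1\le i<j$ to maximize $\lambda_{ik}(\hat c_y)-\lambda_{ik+1}(\hat c_y)$. Replace $\hat P$ by the projector onto the $ik$ leading eigenvectors of $\hat c_y$.

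We claim that $\hat P$ always lies within $C_0\eta$ of an orthogonal projector $P\in\mathcal B$, with one $C_0\le C$ for all rounds. Suppose this holds at the start of a round. Put
$$c_y=\Pi(P(2I+y)P)=P(2I+\Pi y)P.$$
This matrix has $jk$ nonzero eigenvalues. They lie in $[1,3]$ and come in groups of $k$ equal values.

The algebra $P\mathcal BP$ contains a traceless Hermitian $z$ with $\|z\|_{\rm F}=1$. Some basis element $y$ satisfies $|\langle z,c_y\rangle|=|\langle z,y\rangle|\ge1/N$. This $c_y$ has Frobenius distance at least $1/N$ from the multiples of $P$, so one of its $j-1$ gaps is at least $N^{-3}$. For small $\eta$, the gap selected by the procedure is therefore at least $N^{-3}/2$.

The selected $\hat c_y$ lies within $C_1\eta$ of the Hermitian element $\Pi(\hat P(2I+y)\hat P)$ of $\mathcal B$, where $C_1$ does not depend on $C_0$. By (P1), the new $\hat P$ is within $4N^3C_1\eta$ of a spectral projector of that element. This proves the claim with $C_0=4N^3C_1$. After fewer than $r$ rounds, $P=U(I\otimes uu^*)U^*$ for a unit vector $u$.

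*Step 3: matrix units.* The map $z\mapsto\Pi(zP)$ is the orthogonal projector onto the $r$-dimensional space $\mathcal BP$. Let $\hat z_1,\dots,\hat z_r$ be leading left singular vectors of $z\mapsto\hat\Pi(z\hat P)$. By (P1) and (P2),
$$\hat z_i\approx k^{-1/2}U(I\otimes v_iu^*)U^*$$
for an orthonormal basis $v_1,\dots,v_r$ of $\mathbb F^r$. The procedure returns
$$\hat\pi(E_{ij})=k\,\hat\Omega^{1/2}\hat z_i\hat z_j^*\hat\Omega^{-1/2}.$$
Since $\Omega^{1/2}U=J(h_0\otimes h)^{1/2}$, the assertion holds with $g=h^{1/2}[v_1,\dots,v_r]$. ∎

### 3.3. Recovery of edges and cores

For $e=vw$, put $F=A_{R_{vw}}$ and $G=A_{R_{wv}}$, with the index of $e$ ordered last. By (B1), $S_{Q_e}(A)$ is the matrix space $S$ of the next lemma, with $r=r_e$ and $pq=D_e$.

**Lemma 3.3.** *Let $F$ and $G$ have $pr$ and $qr$ columns, Frobenius norm at most one, and $\sigma_{\min}\ge1/\kappa$. Put*
$$S=\{F(c\otimes I_r)G^\top:c\in\mathbb F^{p\times q}\},$$
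*and suppose $\|\Pi_{\hat S}-\Pi_S\|\le\eta\le1/C$. A procedure that uses only $(\hat S,p,q,r)$ returns linear maps $\hat\pi,\hat\pi'$ such that, for some $g$ with $\operatorname{cond}(g)\le C$ and all $\|x\|\le1$,*
$$\hat\pi(x)\approx F(I_p\otimes gxg^{-1})F^+,\qquad\hat\pi'(x)\approx G(I_q\otimes g^{-\top}xg^\top)G^+.$$
*Moreover, the columns of the matrices in $\hat S$ span at least $pr$ dimensions, and their rows span at least $qr$.*

*Proof.* Take an orthonormal basis $(\hat s_i)$ of $\hat S$, and an orthonormal basis $s_i=F(c_i\otimes I)G^\top\approx\hat s_i$ of $S$. The isomorphism $t\mapsto\sum_it_ic_i$ has singular values in $[1/C,C]$. Hence $\sum_is_is_i^*$ has the same range as $F$, and its nonzero eigenvalues are at least $1/C$. The same holds for $G$ and the matrices $s_i^\top$. Weyl's inequality now gives the last assertion.

Let $\hat U$ consist of $pr$ leading eigenvectors of $\sum_i\hat s_i\hat s_i^*$. Let $\hat V$ consist of $qr$ leading eigenvectors of $\sum_i\hat s_i^\top(\hat s_i^\top)^*$. By (P1), $\hat U\hat U^*\approx FF^+$ and $\hat V\hat V^*\approx GG^+$. The square matrices $F_1=\hat U^*F$ and $G_1=\hat V^*G$ therefore have singular values in $[1/C,1]$, and
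$$\hat t_i:=\hat U^*\hat s_i(\hat V^*)^\top\approx t_i:=F_1(c_i\otimes I)G_1^\top.$$

Consider the map $\mathcal L(a\oplus a')=(at_i-t_ia')_i$ on block diagonal matrices. We claim that
$$\ker\mathcal L=\{J(I_{p+q}\otimes x)J^{-1}:x\in\mathbb F^{r\times r}\},\qquad J=F_1\oplus G_1^{-\top},$$
and that the nonzero singular values of $\mathcal L$ are at least $1/C$. After changes of basis whose norms and inverse norms are at most $C$, we may assume that $F_1$ and $G_1$ are identities and that the $c_i$ are the matrix units. The $(k,l)$ block of $a(E_{ij}\otimes I)-(E_{ij}\otimes I)a'$ is
$$\delta_{jl}a_{ki}-\delta_{ki}a'_{jl}.$$
These expressions include every off-diagonal block of $a$ and $a'$, up to sign, and every difference $a_{ii}-a'_{jj}$. Both claims follow.

Define $\hat{\mathcal L}$ using the $\hat t_i$. Let $\hat{\mathcal A}$ be spanned by eigenvectors for the $r^2$ smallest eigenvalues of $\hat{\mathcal L}^*\hat{\mathcal L}$. By (P1), Lemma 3.2 applies to $\hat{\mathcal A}$ with $k=p+q$. Denote the two diagonal blocks of its output by $\hat a(x)$ and $\hat a'(x)$, and return
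$$\hat\pi(x)=\hat U\hat a(x)\hat U^*,\qquad\hat\pi'(x)=\hat V\hat a'(x^\top)^\top\hat V^*.$$
The estimates follow from $\hat UF_1\approx F$ and $F_1^{-1}\hat U^*\approx F_1^{-1}\hat U^*FF^+=F^+$, and from the same relations for $G$. ∎

The procedures do not use $\kappa$, and the estimates hold for every choice of bases and every way of breaking ties. One run can therefore be analyzed with respect to two different networks.

---

**Algorithm 1** (direct decomposition from local Gram matrices)

**Input:** the format, the block system, and density matrices $\hat\rho_e$ on $H_{Q_e}$ and $\hat\rho_v$ on $H_{T_v}$.

1. For each edge $e=vw$, let $\hat S_e$ be the span of $D_e$ leading eigenvectors of $\hat\rho_e$. Apply Lemma 3.3 to obtain $\hat\pi_{vw}=\hat\pi$ and $\hat\pi_{wv}=\hat\pi'$.
2. For each vertex $v$, define the matrix $\hat M_v$ on $H_v\otimes W_v$ by requiring, for all matrices $y$ and $x_w$,
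$$\operatorname{tr}\Big[\hat M_v\Big(y\otimes\bigotimes_{w\sim v}x_w\Big)\Big]=\operatorname{tr}\Big[\hat\rho_v\Big(y\otimes\bigotimes_{w\sim v}\hat\pi_{wv}(x_w)\Big)\Big].\tag{3.2}$$
3. Let $\hat A_v$ be a leading left singular vector of $\hat M_v$.

**Output:** the cores $\hat A$. If step 1 is undefined at an edge, use zero maps at that edge.

---

Define the residuals
$$\eta_e=\|(I-P_{Q_e})\hat\rho_e\|_1,\qquad\eta_v=\|(I-P_{T_v})\hat\rho_v\|_1.$$
Given a threshold $\eta_0$, call an edge *good* if $\eta_e\le\eta_0$ and $\lambda_{D_e}(\hat\rho_e)\ge\mu/2$. Call a vertex *good* if $\eta_v\le\eta_0$ and all its edges are good.

**Proposition 3.4.** *There is a threshold $\eta_0\ge1/C$ for which the following holds.*

*(a) There is a gauge $g$ such that every good vertex satisfies*
$$\sin\angle\big(A_v,(\hat A\cdot g^{-1})_v\big)\le C\Big(\eta_v+\sum_{e\ni v}\eta_e\Big).$$

*(b) Let $B$ be any tuple such that $\operatorname{range}\hat\rho_e\subseteq S_{Q_e}(B)$ and $\operatorname{range}\hat\rho_v\subseteq S_{T_v}(B)$ for all $e$ and $v$. Then there is a gauge $g'$ such that $\hat A_v$ is a multiple of $(B\cdot g')_v$ at every good vertex.*

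*Proof.* (a) At a good edge, $\hat\rho_e$ is invertible on $\hat S_e$, with inverse of norm at most $2/\mu$. Thus $\|(I-P_{Q_e})\Pi_{\hat S_e}\|\le2\eta_e/\mu$. Both projectors have rank $D_e$, so their difference obeys the same bound. Lemma 3.3 gives $g_{vw}$ and $g_{wv}=g_{vw}^{-\top}$ of condition number at most $C$. On the other edges take the identity.

Fix a good vertex $v$. Put $\eta=\eta_v+\sum_{e\ni v}\eta_e$ and $F_w=A_{R_{wv}}(I\otimes g_{wv})$. Then
$$\hat\pi_{wv}(x)\approx\pi_{wv}(x):=F_w(I\otimes x)F_w^+\qquad(\|x\|\le1).$$
By (B2) we may form
$$\Theta=I_{H_v}\otimes\bigotimes_{w\sim v}F_w:\ H_v\otimes W_v\otimes W'\to H_{T_v},$$
where $W'$ collects the remaining boundary indices of the blocks $R_{wv}$. Let $a=(A\cdot g)_v$. The gauges on the edges at $v$ cancel in the contraction, so $S_{T_v}(A)\subseteq\Theta(a\otimes W')$.

Replace $\hat\pi_{wv}$ by $\pi_{wv}$ and $\hat\rho_v$ by $P_{T_v}\hat\rho_v$ in (3.2). The resulting matrix is
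$$M=\operatorname{tr}_{W'}\big(\Theta^+P_{T_v}\hat\rho_v\Theta\big).$$
The range of $\Theta^+P_{T_v}$ lies in $a\otimes W'$, so the range of $M$ lies in $\mathbb Fa$. Since $\Theta\Theta^+P_{T_v}=P_{T_v}$, we also have
$$\operatorname{tr}M=\operatorname{tr}(P_{T_v}\hat\rho_v)\ge1-\eta_v.$$
Hence $M$ has rank one and range $\mathbb Fa$, and $1/2\le\|M\|\le C$.

The matrix $\hat M_v-M$ has $(\dim W_v)^2\le C$ blocks of size $n_v\times n_v$. Each is a partial trace of a matrix of trace norm at most $C\eta$. So $\hat M_v\approx M$, and (P1) applied to $MM^*$ gives $\sin\angle(\hat A_v,a)\le C\eta$. Applying $g^{-1}$ multiplies the sine by at most $\prod_w\operatorname{cond}(g_{vw})\le C$.

(b) At a good edge, $\operatorname{rank}\hat\rho_e\ge D_e\ge\dim S_{Q_e}(B)$. Hence $\hat S_e=S_{Q_e}(B)$. The last assertion of Lemma 3.3, applied with $A$, shows that $B_{R_{vw}}$ and $B_{R_{wv}}$ are injective.

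After rescaling these two matrices, apply Lemma 3.3 again, now with $B$, its own condition number, and $\eta=0$. This gives a gauge $g'$ for which
$$\hat\pi_{wv}(x)=B_{R_{wv}}\big(I\otimes g'_{wv}x(g'_{wv})^{-1}\big)B_{R_{wv}}^+$$
holds exactly on all good edges. At a good vertex, the computation in (a), carried out for $B$, has no error term. It shows that $\hat M_v$ has trace one and that its range is spanned by $(B\cdot g')_v$. ∎

### 3.4. The stable fundamental theorem

**Theorem 3.5 (stable fundamental theorem).** *Let $A$ be $\kappa$-normal for a block system of locality $b$. Let $B$ be any tuple of the same format with $\tau(B)\ne0$. There is a gauge $g$ such that*
$$\cos\angle\big(\tau(A),\tau(B)\big)\le\exp\Big(-\frac1C\sum_{v\in V}\sin^2\angle\big(A_v,(B\cdot g)_v\big)\Big),$$
*where $C\le(2\kappa)^{c}$ and $c$ depends only on $b$.*

*Proof.* For each region $\Lambda$ among the $\Lambda_e$ and $T_v$, the space $S_\Lambda(B)$ is nonzero by (2.1). Choose a unit vector $y_\Lambda\in S_\Lambda(B)$ that minimizes
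$$s_\Lambda=\|(I-P_\Lambda)y_\Lambda\|.$$
Then $\|P_\Lambda\Pi_{S_\Lambda(B)}\|=(1-s_\Lambda^2)^{1/2}$.

Take a class of pairwise disjoint regions. By (2.1), $\bigotimes_\Lambda P_\Lambda$ fixes $\tau(A)$ and $\bigotimes_\Lambda\Pi_{S_\Lambda(B)}$ fixes $\tau(B)$. The cosine is therefore at most $\prod_\Lambda(1-s_\Lambda^2)^{1/2}$, the product being over that class. Taking the best of the $b$ classes gives
$$\cos\angle\big(\tau(A),\tau(B)\big)\le\exp\Big(-\frac1{2b}\sum_\Lambda s_\Lambda^2\Big),\tag{3.3}$$
where the sum is over all regions.

Run Algorithm 1 with $\hat\rho_v=y_{T_v}y_{T_v}^*$, and with $\hat\rho_e$ the Gram matrix of $y_{\Lambda_e}$ on $H_{Q_e}$. By (2.1), $\eta_e\le s_{\Lambda_e}$ and $\eta_v\le s_{T_v}$, and the hypothesis of Proposition 3.4(b) holds. Put $s_0=\min\{\eta_0,\mu/4\}$. If $s_{\Lambda_e}\le s_0$, Lemma 3.1 applied to the normalized vector $P_{\Lambda_e}y_{\Lambda_e}$ gives $\lambda_{D_e}(\hat\rho_e)\ge\mu-2s_{\Lambda_e}\ge\mu/2$. So $e$ is good.

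Combining the two parts of Proposition 3.4, we obtain
$$\sin\angle\big(A_v,(B\cdot g'g^{-1})_v\big)\le C\Big(s_{T_v}+\sum_{e\ni v}s_{\Lambda_e}\Big)$$
at every good vertex. At any other vertex the sum in parentheses exceeds $s_0$, so the inequality holds there too once $C\ge1/s_0$. Square, sum over $v$, and use (3.3). ∎

Networks $B$ with smaller ranks are covered by padding with zeros.

**Remark 3.6 (sharpness).** The exponential rate has the right order in $d$, and $C$ must grow polynomially in $\kappa$. On a ring with $r=2$ and $n=4$, let every $A_v$ have the slices $E_{11},E_{22},\delta E_{12},\delta E_{21}$, where $0<\delta\le1$. This tuple is $\kappa$-normal for $\kappa=2/\delta$. Let $B_v$ keep only the first slice. Then
$$\cos^2\angle\big(\tau(A),\tau(B)\big)=\big((1+\delta^2)^d+(1-\delta^2)^d\big)^{-1}\ge\tfrac12e^{-d\delta^2}.$$
Every gauge leaves $B_v$ supported on the first slice, so the sum in Theorem 3.5 is at least $d/2$. Letting $d\to\infty$ forces $C\ge\kappa^2/4$. The case $\delta=0$ shows that normality cannot be dropped.

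### 3.5. Embedded submanifold and curvature

We also need an estimate in the opposite direction. It must be relative to $\|\tau(A)\|$, which can be exponentially small in $d$. For a tuple $\xi$, write $\|\xi\|^2=\sum_v\|\xi_v\|_{\rm F}^2$.

**Lemma 3.7.** *Let $t=\sum_v\|\xi_v\|_{\rm F}\le1/(4\kappa)$ and $X(s)=\tau(A+s\xi)$ for $s\in[0,1]$. Then $A+s\xi$ is $4\kappa$-normal, and $X'(s)=O(s)X(s)$ for operators with*
$$\|O(s)\|\le4\kappa t,\qquad\|O'(s)\|\le C\|\xi\|^2.$$
*In particular, $\|X(s)-X(0)\|\le8\kappa t\|X(0)\|$ and $\tau(A)\ne0$.*

*Proof.* Write $A(s)=A+s\xi$. By (2.1), $\|A(s)_R-A_R\|\le e^t-1\le1/(2\kappa)$, and every product of core norms is at most $e^t\le2$. This gives the normality.

For each $v$, fix a block $R=R_{vw}$. Let $N_v(s)$ be $A(s)_R$ with the core at $v$ replaced by $\xi_v$, and put $O_v(s)=N_v(s)A(s)_R^+$. Applied to $X(s)$, this operator replaces the core at $v$ by $\xi_v$. So $X'=OX$ with $O=\sum_vO_v$. We have
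$$\|O_v\|\le4\kappa\|\xi_v\|_{\rm F},\qquad\|O_v'\|\le C\|\xi_v\|_{\rm F}\sum_{u\in R}\|\xi_u\|_{\rm F}.$$
Each chosen block has at most $b$ vertices, and each vertex lies in at most $2b$ chosen blocks. Summation gives the two operator bounds.

Grönwall's inequality gives $\|X(s)-X(0)\|\le(e^{4\kappa t}-1)\|X(0)\|\le8\kappa t\|X(0)\|$. If $\tau(A)$ were zero, the nonzero polynomial map $\tau$ would vanish near $A$, which is impossible. ∎

Let $\mathcal M$ be the set of normal tensors, assumed nonempty. Let $\mathcal V$ be the Euclidean closure of the whole image of $\tau$.

**Theorem 3.8 (embedded geometry).** *The set $\mathcal M$ is open in $\mathcal V$ and is an embedded submanifold of $H_V$. Its dimension over $\mathbb F$ is*
$$\sum_vn_v\prod_{e\ni v}r_e-\sum_e(r_e^2-1)-d+1.$$
*The fibers of $\tau$ over $\mathcal M$ are the gauge orbits. If $X$ is $\kappa$-normal, then*
$$\|(I-\Pi_{\mathrm T_X\mathcal M})(Y-X)\|\le\frac{C\sqrt d}{\|X\|}\|Y-X\|^2\quad\text{for all }Y\in\mathcal V.\tag{3.4}$$
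*Every tensor within distance $\|X\|/(C\sqrt d)$ of $X$ has a unique best approximation in $\mathcal V$, and this approximation is $4\kappa$-normal.*

*Proof.* Let $X=\tau(A)$.

*Step 1: lifting.* Suppose $Y=\tau(B)$ and $\varepsilon:=\|Y-X\|/\|X\|<1/(C\sqrt d)$. The cosine of their angle is at least $(1-\varepsilon^2)^{1/2}$. Theorem 3.5 gives a gauge and nonzero scalars with $(B\cdot g)_v=\alpha_v(A_v+\xi_v)$ and $\|\xi\|\le C\varepsilon$. Put $\alpha=\prod_v\alpha_v$. Since $t\le\sqrt d\|\xi\|$, Lemma 3.7 yields
$$Y=\alpha\,\tau(A+\xi),\qquad\|\xi\|\le C\varepsilon,\qquad|\alpha-1|\le C\sqrt d\,\varepsilon.\tag{3.5}$$
By compactness, (3.5) extends to all $Y\in\mathcal V$ in the same ball. So every such $Y$ is $4\kappa$-normal, and $\tau$ maps each neighborhood of $A$ onto a neighborhood of $X$ in $\mathcal V$. Taking $\varepsilon=0$ identifies the fiber with the gauge orbit.

*Step 2: constant rank.* The tangent space to the orbit consists of the tuples $(A_v\sum_{w\sim v}x_{vw})_v$. Here $x_{vw}$ acts on the index of the edge $vw$, and $x_{wv}=-x_{vw}^\top$. Suppose such a tuple vanishes. On every block the inner terms cancel, and injectivity forces the Kronecker sum of the boundary terms to vanish. So all $x_{vw}$ are scalar, and these scalars form a circulation on the graph. Conversely, every circulation gives the zero tuple. The orbit therefore has dimension $\sum_e(r_e^2-1)+d-1$.

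Now let $\mathrm D\tau(A)[\xi]=0$, so that $\tau(A+s\xi)=X+O(s^2)$. By Step 1, after moving all scalars to one vertex, there are gauges $g^s$ with
$$(A+s\xi)\cdot g^s=A+O(s^2).$$
Contract this identity over a block and use injectivity. The tensor product of the boundary gauges is $I+O(s)$, so each $g^s_{vw}$ is a scalar multiple of a matrix $I+O(s)$. The scalar parts rescale the cores by factors $1+O(s)$ with product one. They can be replaced by scalars $1+O(s)$ on a spanning tree. Thus we may take $g^s=I+O(s)$. Expanding the identity shows that $\xi$ is within $O(s)$ of the tangent space to the orbit, and hence belongs to it.

So $\tau$ has the stated constant rank on the open set of normal tuples. By the rank theorem, a small neighborhood of $A$ is mapped onto an embedded submanifold. By Step 1, this image is a neighborhood of $X$ in $\mathcal V$.

*Step 3: curvature.* Inequality (3.4) is trivial if $\varepsilon\ge1/(C\sqrt d)$. Otherwise use (3.5) and put $Y(s)=\alpha^s\tau(A+s\xi)$. Lemma 3.7 gives
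$$Y'=(O+\log\alpha)Y,\qquad Y''=O'Y+(O+\log\alpha)Y'.$$
Let $m_1$ and $m_2$ be the maxima of $\|Y'\|/\|X\|$ and $\|Y''\|/\|X\|$ on $[0,1]$. Then
$$m_2\le C\varepsilon^2+C\sqrt d\,\varepsilon\,m_1,\qquad m_1\le\varepsilon+m_2.$$
After shrinking the ball, we may assume $C\sqrt d\,\varepsilon\le1/2$ here. Hence $m_2\le C\sqrt d\,\varepsilon^2$. Since $Y'(0)\in\mathrm T_X\mathcal M$, Taylor's formula gives (3.4).

*Step 4: best approximation.* Let $Y_1,Y_2$ be nearest points to $Z$ in the closed set $\mathcal V$. They lie within $2\|Z-X\|$ of $X$, so they are $4\kappa$-normal and have norm at least $\|X\|/2$. Also $Z-Y_1\perp\mathrm T_{Y_1}\mathcal M$. By (3.4) at $Y_1$,
$$\|Y_2-Y_1\|^2=2\operatorname{Re}\langle Z-Y_1,Y_2-Y_1\rangle\le C\sqrt d\,\frac{\|Z-X\|}{\|X\|}\|Y_2-Y_1\|^2.$$
In a ball of the stated size this forces $Y_1=Y_2$. ∎

For injective rings, Theorem 3.8 identifies the quotient manifold of [12] with an embedded submanifold. For single-vertex blocks, embeddedness alone can also be deduced from the description of $\mathcal M$ as an orbit of an algebraic group; compare [2, 17]. That description gives no estimates.

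### 3.6. Uniform networks

A uniform network repeats one core at every vertex of $(\mathbb Z/L)^m$.

**Corollary 3.9.** *Let $A_\circ,B_\circ$ be cores of the same format, generating tensors $X_L,Y_L$. Suppose the contraction of $A_\circ$ over a cube of side $\ell$ is injective. Then one of the following holds.*

*(i) $A_\circ$ is a multiple of $B_\circ\bigotimes_{i=1}^m(g_i\otimes g_i^{-\top})$ for invertible matrices $g_i$, where the two factors act on the edges in the directions $\pm u_i$.*

*(ii) There is $\gamma>0$ with $|\langle X_L,Y_L\rangle|\le e^{-\gamma L^m}\|X_L\|\|Y_L\|$ for all large $L$.*

*Proof.* Suppose (ii) fails. The constants $\kappa$ and $b$ do not depend on $L$. So, along a sequence $L\to\infty$, Theorem 3.5 gives gauges for which the sum of squared sines is $o(L^m)$. Averaging over translations, we may assume that the sum over the box $[-\ell,\ell]^m$ tends to zero.

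For each cube $R$ of side $\ell$ in this box, we get $B_RG_L\to A_R$, where $G_L$ is a multiple of the tensor product of the gauges on $\partial R$. Hence $B_R$ is injective and $G_L\to B_R^+A_R$. This limit is invertible and is the same for all $R$. Each boundary gauge therefore converges, up to scalars, to an invertible matrix that depends only on the position of its edge relative to $R$.

The edges $(0,u_i)$ and $(-u_i,0)$ have the same position relative to the cubes $[1-\ell,0]^m$ and $[1-\ell,0]^m-u_i$. Their gauges thus have a common limit $g_i$ up to scalars. Passing to the limit at the vertex $0$ gives (i). ∎

Thus any overlap that is not exponentially small in the volume forces an exact local relation between the two cores.

## 4. Direct methods for networks with loops

We now apply Algorithm 1 to three kinds of data. Let $h$ be the largest dimension of the spaces $H_{Q_e}$ and $H_{T_v}$. For fixed $b$, it is polynomial in the mode sizes. As is customary for TT-SVD, we use exact arithmetic and count a dense eigenvalue or singular value decomposition as a polynomial-time operation. Algorithm 1 then costs $d\,h^{O(1)}$ operations for fixed $b$.

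### 4.1. Quasi-optimal approximation

Let $Z\in H_V\otimes\mathcal K$ be a unit vector. The auxiliary space $\mathcal K$ is needed only for mixed quantum states. Let $\operatorname{err}(B)$ be the distance from $Z$ to the subspace $\tau(B)\otimes\mathcal K$.

**Theorem 4.1.** *Run Algorithm 1 on density matrices within trace-norm distance $\gamma$ of the Gram matrices of $Z$. Then, for every $\kappa$ and every $\kappa$-normal $A$,*
$$\operatorname{err}(\hat A)\le C\big(\sqrt d\,\operatorname{err}(A)+d\gamma\big).$$

*Proof.* Put $\varepsilon=\operatorname{err}(A)$. Since $\operatorname{err}(\hat A)\le1$, we may assume that $\sqrt d\,\varepsilon+d\gamma$ is below any prescribed threshold of the form $1/C$. Write $Z=Z_0+Z_1$, where $Z_0$ is the projection onto $\tau(A)\otimes\mathcal K$ and $\|Z_1\|=\varepsilon$.

Let $\Lambda$ be one of the regions $Q_e,T_v$, and let $\rho_\Lambda$ be the Gram matrix of $Z$ on $H_\Lambda$. We have $(I-P_\Lambda)Z_0=0$. For a suitable unitary $U_\Lambda$ on $H_\Lambda$, it follows that
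$$\|(I-P_\Lambda)\rho_\Lambda\|_1=|\langle Z,U_\Lambda(I-P_\Lambda)Z_1\rangle|\le|\langle\zeta_\Lambda,Z_1\rangle|+\varepsilon^2,$$
where $\zeta_\Lambda=(I-P_\Lambda)U_\Lambda^*Z_0$ has norm at most one.

If $\Lambda$ and $\Lambda'$ are disjoint, then $P_\Lambda\zeta_\Lambda=0$ and $P_\Lambda\zeta_{\Lambda'}=\zeta_{\Lambda'}$. So $\zeta_\Lambda\perp\zeta_{\Lambda'}$. Bessel's inequality in each of the $b$ classes gives $\sum_\Lambda|\langle\zeta_\Lambda,Z_1\rangle|^2\le b\varepsilon^2$. There are at most $(b+1)d$ regions, and therefore
$$\sum_e\eta_e+\sum_v\eta_v\le C\big(\sqrt d\,\varepsilon+d\varepsilon^2+d\gamma\big)\le C\big(\sqrt d\,\varepsilon+d\gamma\big).$$

Lemma 3.1, applied to $Z_0/\|Z_0\|$, gives $\lambda_{D_e}(\hat\rho_e)\ge\mu-2\varepsilon-\gamma\ge\mu/2$. Hence all vertices are good. By Proposition 3.4(a), a gauge and a rescaling turn $\hat A$ into $A+\xi$ with $\sum_v\|\xi_v\|_{\rm F}\le C(\sqrt d\,\varepsilon+d\gamma)$. Lemma 3.7 then gives
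$$\sin\angle\big(\tau(A),\tau(\hat A)\big)\le C\big(\sqrt d\,\varepsilon+d\gamma\big).$$
Finally, $\operatorname{err}(\hat A)\le\varepsilon+\sin\angle(\tau(A),\tau(\hat A))$. ∎

Take $\mathcal K=\mathbb F$ and $\gamma=0$, and let $\hat X$ be the projection of $Z$ onto the span of $\tau(\hat A)$. By homogeneity, every tensor $Z$ satisfies
$$\|Z-\hat X\|\le C\sqrt d\,\inf\{\|Z-X\|:X\text{ is }\kappa\text{-normal}\}.$$
The output has the prescribed graph and ranks, and the bound holds for all $\kappa$ at once. Only the final scalar requires a contraction of the network.

### 4.2. Completion from local entries

**Corollary 4.2.** *Let $X$ be normal and let $i^*$ be a multi-index with $X(i^*)\ne0$. Observe the entries whose index differs from $i^*$ only inside one region $\Lambda_e$ or $T_v$. From these entries, Algorithm 1 computes cores $\hat A$ such that $\tau(\hat A)$ is a nonzero multiple of $X$.*

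*Proof.* Freezing the indices outside a region $\Lambda$ at $i^*$ gives a nonzero vector in $S_\Lambda(A)$. Normalize these vectors and use their Gram matrices as input. All residuals vanish, and all edges are good by Lemma 3.1. Apply Proposition 3.4(a). ∎

The entry $X(i^*)$ determines the remaining scalar. For bounded mode sizes and locality, $O(d)$ entries are used. The corollary covers every injective ring with arbitrary ranks. By Proposition 2.3, it also covers generic rings with any $n\ge2$ and $d\ge6\lceil\log_nr\rceil$. In the regime treated by [5], that method uses fewer entries as a function of $n$.

### 4.3. Tomography

Let $\mathbb F=\mathbb C$, and let $\varrho$ be an unknown density matrix on $H_V$. The *infidelity* of a tuple $B$ is $\mathcal I(B)=1-\langle X,\varrho X\rangle$, where $X=\tau(B)/\|\tau(B)\|$. Set $\mathcal I(B)=1$ if $\tau(B)=0$.

**Corollary 4.3.** *Given $\kappa$ and $\varepsilon,\delta\in(0,1)$, there is an algorithm that makes nonadaptive single-site measurements on*
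$$C\,h^{O(1)}d^2\varepsilon^{-2}\log(d/\delta)$$
*copies of $\varrho$ and runs in time polynomial in this number. With probability at least $1-\delta$, it returns cores $\hat A$ such that*
$$\mathcal I(\hat A)\le Cd\,\inf\{\mathcal I(A):A\text{ is }\kappa\text{-normal}\}+\varepsilon^2.$$
*In particular, every $\kappa$-normal PEPS is learned to trace distance $\varepsilon$, as a PEPS with the same graph and ranks.*

*Proof.* Expand each reduced state on $H_{Q_e}$ or $H_{T_v}$ in an orthonormal basis of products of single-site Hermitian matrices. There are at most $h^2$ coefficients. Each is the mean of a product of single-site measurement outcomes bounded by one. Regions in the same class can be measured on the same copy.

By Hoeffding's inequality and a union bound, $C\,h^{O(1)}\gamma^{-2}\log(d/\delta)$ copies give all reduced states to Frobenius error $\gamma/\sqrt h$. Projecting onto the convex set of density matrices does not increase this error, so the trace-norm error is at most $\gamma$.

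Let $Z$ be a purification of $\varrho$. Then $\operatorname{err}(B)^2=\mathcal I(B)$ for every $B$. Apply Theorem 4.1 with $\gamma=\varepsilon/(2Cd)$. ∎

Combining this with Proposition 2.3 removes the conditioning hypothesis in the smoothed setting. Fix the lattice dimension, the mode size, and the rank. Then an arbitrary PEPS on a large torus becomes learnable in polynomial time, with high probability, after an inverse-polynomial Gaussian perturbation of its normalized cores.

These statements are consistent with the hardness result [14]. That result concerns computing local data from the cores, whereas Algorithm 1 computes the cores from local data.

## 5. Conclusion

We have shown that a normal tensor determines its cores stably, with a constant that depends on local conditioning and not on the size of the network. The reconstruction behind this result gives tensor rings and PEPS several tools of the tensor train format: an embedded manifold with a curvature bound, a direct quasi-optimal decomposition, and efficient tomography.

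Several questions remain. We have not optimized the exponent in $C\le(2\kappa)^c$, and we have not tested Algorithm 1 numerically. We do not know whether the factor $d^2$ in Corollary 4.3 can be lowered to $d$ in polynomial time. Finally, PEPS with topological order are not normal, and a stable theory for them would have to account for their symmetries on the edges.
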